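\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\arr}{\mathcal{A}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\cyclic}{V_{\textup{cyclic}}}
\newcommand{\cocyclic}{V_{\textup{cocyclic}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
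\renewcommand{\phi}{\varphi}

\title{Sharp linear inequalities between face numbers of\\ levels in arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a simple arrangement of $n$ hemispheres in $S^d$. Eckhoff, Linhart, and Welzl conjectured that for $k\leq (n-d-2)/2$, the number of faces of any given dimension and of level at most $k$ is largest when the arrangement is polar dual to a neighborly polytope. We prove this, for every $d$ and for faces of every dimension, for $k$ up to roughly $2n/d$. The precise condition is $n\geq d+1+qk+(q-1)\floor{d/2}$, where $q$ is any prime power with $q\geq\floor{d/2}+2$. For arrangements that come from point sets, $q\geq\floor{d/2}+1$ suffices. The sublevels in this range need not lie in a hemisphere. We do not settle the conjecture for larger $k$.

The result follows from a sharp upper bound for the partial sums $g_{\leq j,k}$ of the \emph{$g$-matrix} of Streltsova and Wagner. This bound holds when $(j+2)(j+k)$ is at most about $n-d$, however large $d$ is. By Gale duality, it also extends the Generalized Lower Bound Theorem from polytopes to sublevels. The proof interprets $g_{\leq j,k}$ as the dimension of a cohomology group on a product of two projective spaces and applies the Frobenius map to one factor only.
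\end{abstract}

\section{Introduction}

The face numbers of a simple polytope satisfy the Dehn--Sommerville equations and two basic families of inequalities: McMullen's Upper Bound Theorem \cite{McMullen} and the Generalized Lower Bound Theorem, proved by Stanley \cite{Stanley}. A simple polytope is the $0$-level of a simple arrangement, and one would like to know how much of this theory survives at higher levels.

For the equations, Streltsova and Wagner \cite{SW1} gave a complete answer. They showed that the face numbers of all levels are encoded by a \emph{$g$-matrix}, whose first quadrant is subject to no linear relation. Much less is known about the inequalities. In this paper, we prove sharp versions of both bound theorems for higher levels, in all dimensions and in an explicit range of levels.

\subsection{Sublevels and the Generalized Upper Bound Conjecture}

We use the notation of \cite{SW1}. Let $n>r=d+1\geq1$, and let $V=\{v_1,\dots,v_n\}\subset\R^r$ be a vector configuration in general position (any $r$ of the vectors are linearly independent). We also write $V\in\R^{r\times n}$. The hemispheres $\{u\in S^d\colon\langle v_i,u\rangle>0\}$ form an arrangement $\arr(V)$, which subdivides $S^d$ into a regular cell complex. We identify a face with its sign vector $F=(\sgn\langle v_i,u\rangle)_{i\in[n]}$, and we write $F_+$, $F_0$, $F_-$ for the sets of indices with the respective sign. The face $F$ has dimension $d-|F_0|$ and \emph{level} $|F_-|$.

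\begin{definition}[Face numbers]
Let $f_{s,t}(V)$ be the number of faces with $|F_0|=s$ and $|F_-|=t$, and set
\[
f_V(x,y):=\sum_{s,t}f_{s,t}(V)\,x^sy^t,\qquad f_{s,\leq k}(V):=\sum_{t\leq k}f_{s,t}(V).
\]
The faces of level at most $k$ form the \emph{$(\leq k)$-sublevel} of $\arr(V)$.
\end{definition}

A set $Z\subseteq[n]$ is \emph{extremal} if some face $F$ has $F_0=Z$ and $F_-=\emptyset$. The configuration is \emph{pointed} if $\emptyset$ is extremal. In that case it corresponds to a set of $n$ points in $\R^d$, and $f_{d,\leq k}(V)$ is the number of $(\leq k)$-facets of this set. The configuration is \emph{neighborly} if all sets of size at most $\floor{d/2}$ are extremal, and \emph{coneighborly} if there are no faces of level at most $\floor{\frac{n-r-1}{2}}$. The vectors $(1,i,\dots,i^d)$, $i\in[n]$, form a neighborly configuration $\cyclic(n,r)$. Negating every other one gives a coneighborly configuration $\cocyclic(n,r)$.

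The following conjecture was made in slightly different forms by Eckhoff \cite{Eckhoff}, Linhart \cite{Linhart}, and Welzl \cite{Welzl}. We state it as in \cite{SW2}.

\begin{conjecture}[Generalized Upper Bound Conjecture]\label{conj}
If $V\in\R^{r\times n}$, $0\leq s\leq d$, and $0\leq k\leq\floor{\frac{n-r-1}{2}}$, then $f_{s,\leq k}(V)\leq f_{s,\leq k}(\cyclic(n,r))$.
\end{conjecture}

The case $k=0$ is the Upper Bound Theorem. Random sampling gives the bound up to a factor depending on $d$ \cite{CS}. For vertices ($s=d$), the conjecture was proved in the plane by Peck \cite{Peck} and by Alon and Gy\H{o}ri \cite{AG}, for point sets in $\R^3$ by Welzl \cite{Welzl}, and for arrangements of affine halfspaces in dimension at most $4$ by Linhart \cite{Linhart}. In arbitrary dimension, Wagner \cite{Wagner} obtained the bound for vertices up to a factor of $2$ for halfspaces and $4$ for hemispheres, using the $h$-matrix of Mulmuley \cite{Mulmuley}. Streltsova and Wagner \cite{SW2} settled the case $n=d+4$. Our first result gives the exact bound in every dimension, for a range of $k$ that is linear in $n$.

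\begin{theorem}[Upper Bound Theorem for Sublevels]\label{thm:UBT}
Let $V\in\R^{r\times n}$ and $0\leq k\leq\floor{\frac{n-r-1}{2}}$. Let $c\geq0$ be such that all subsets of $[n]$ with fewer than $c$ elements are extremal. Suppose that some prime power $q\geq2$ satisfies
\[
q\geq\floor{d/2}+2-c\qquad\text{and}\qquad n\geq d+1+qk+(q-1)\floor{d/2}.
\]
Then $f_{s,\leq k}(V)\leq f_{s,\leq k}(\cyclic(n,r))$ for $0\leq s\leq d$, with equality if $V$ is neighborly.
\end{theorem}

One can take $c=0$ for every $V$, $c=1$ for point sets, and $c=2$ for point sets in convex position. For point sets, the theorem covers the following values of $k$:
\[
\begin{array}{c|cccc}
d&2,\,3&4,\,5&6,\,7&8,\,9\\\hline
k\leq&(n-d-2)/2&(n-d-5)/3&(n-d-10)/4&(n-d-17)/5
\end{array}
\]
For $d\leq3$, this is the whole conjectured range. For large $d$, one can take $q=(1+o(1))d/2$. We do not prove Conjecture~\ref{conj} for $k$ between roughly $n/q$ and $n/2$; see Remark~\ref{rem:limit}.

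\begin{remark}\label{rem:hemisphere}
The classical way to count the faces of a sublevel is to sweep it with a linear function \cite{Clarkson,Mulmuley,Wagner}. A single such sweep covers the sublevel only if it lies in an open hemisphere, and Theorem~\ref{thm:UBT} goes well beyond that situation. For example, let $w_0,\dots,w_{d+1}$ be the vertices of a regular simplex centered at $0\in\R^r$, and place $n/(d+2)$ vectors near each $w_i$. The directions $-w_i$ have level $n/(d+2)$ and sum to zero. So for $k\geq n/(d+2)$, no open hemisphere contains the $(\leq k)$-sublevel. When $n\gg d\gg1$, these values make up about half of the range of the theorem.
\end{remark}

\subsection{Partial Sums of the $g$-Matrix}

For $V,W\in\R^{r\times n}$, Streltsova and Wagner define integers $g_{j,k}(V\to W)$, $0\leq j\leq r$, $0\leq k\leq n-r$, by counting mutations during a continuous motion from $V$ to $W$. They prove \cite[Secs.~1 and~3]{SW1} that
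\begin{gather}
g_{j,k}(V\to W)=-g_{r-j,k}(V\to W),\label{eq:skew}\\
f_W(x,y)-f_V(x,y)=\sum_{j,k}g_{j,k}(V\to W)\,(x+y)^j(1+x)^{r-j}y^k.\label{eq:fg}
\end{gather}

\begin{definition}[Partial sums]
Set $g_{j,k}(V):=g_{j,k}(\cocyclic(n,r)\to V)$, and
\[
g_{\leq j,k}(V):=\sum_{i\leq j}g_{i,k}(V),\qquad g_{j,\leq k}(V):=\sum_{t\leq k}g_{j,t}(V).
\]
\end{definition}

If $V$ is pointed, then the numbers $g_{j,0}(V)$ and $g_{\leq j,0}(V)$ form the $g$-vector and the $h$-vector of the polytope at level $0$. Our main result extends McMullen's bound on the $h$-vector.

\begin{theorem}\label{thm:main}
Let $V\in\R^{r\times n}$, $0\leq j\leq\floor{\frac{r-1}{2}}$, and $0\leq k\leq\floor{\frac{n-r-1}{2}}$. Let $c\geq0$ be such that all subsets of $[n]$ with fewer than $c$ elements are extremal. Suppose that some prime power $q\geq2$ satisfies
\begin{equation}\label{eq:range}
q\geq j+2-c\qquad\text{and}\qquad q(j+k)\leq n-r+j.
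\end{equation}
Then
\begin{equation}\label{eq:main}
g_{\leq j,k}(V)\leq\binom{n-r-k+j}{j}\binom{k+d-j}{k},
\end{equation}
with equality if $V$ is neighborly.
\end{theorem}

The conditions \eqref{eq:range} involve $n$ and $r$ only through the difference $n-r$. Hence the Gale dual statement has no upper limit on the number of vectors.

\begin{theorem}[Generalized Lower Bound Theorem for Sublevels]\label{thm:GLBT}
Let $V\in\R^{r\times n}$, $0\leq j\leq\floor{\frac{r-1}{2}}$, and $0\leq k\leq\floor{\frac{n-r-1}{2}}$. If some prime power $q\geq k+2$ satisfies $q(j+k)\leq r+k$, then
\[
g_{j,\leq k}(V)\geq0.
\]
\end{theorem}

For $k=0$ and $q=2$, there is no further condition on $j$, and we recover the nonnegativity of the $g$-vector of a simple polytope. For $k=1$ and $q=3$, we get $g_{j,0}(V)+g_{j,1}(V)\geq0$ for $j\leq(d-1)/3$. For any fixed $j$ and $k$, the theorem applies in all sufficiently high dimensions. Streltsova and Wagner \cite{SW2} conjectured that the individual entries $g_{j,k}(V)$ in the first quadrant are nonnegative; we make no claim about individual entries with $k>0$.

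\begin{remark}[Method and related work]
We construct a vector space of dimension $g_{\leq j,k}(V)$ and a linear map from it to a space of bihomogeneous polynomials, whose dimension is the right-hand side of \eqref{eq:main}. To prove that this map is injective, we show that a partial Frobenius map is both zero and injective on its kernel.

Several of the ingredients come from earlier work. Labeling the faces of an arrangement by monomials in two sets of variables is the construction of Novik, Postnikov, and Sturmfels \cite{NPS}. The use of Frobenius maps and generic parameters to prove Lefschetz theorems is due to Papadakis and Petrotou \cite{PP} and to Adiprasito, Papadakis, and Petrotou \cite{APP}. Lemma~\ref{lem:detect} is a form of the $p$-anisotropy studied in \cite{AHKKS,KLS}, and \cite{AHKKS} also uses parameters on the moment curve. Moment-curve parameters and a resultant factor appear in the recent proof of the Harary--Hill conjecture \cite{OpenAI} as well. It is known that Frobenius kills the higher homotopy groups of a simplicial commutative ring; see \cite[Sec.~11]{BS}. We need a version of this fact for diagrams of rings, which we derive from a connectivity theorem of Dold and Puppe \cite{DP}.
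\end{remark}

Section~\ref{sec:faces} deduces Theorems~\ref{thm:UBT} and~\ref{thm:GLBT} from Theorem~\ref{thm:main}. Section~\ref{sec:space} constructs the vector space and the linear map. Section~\ref{sec:frob} studies the Frobenius map and completes the proof of Theorem~\ref{thm:main}.

\section{Neighborly Configurations, Face Numbers, and Gale Duality}\label{sec:faces}

Besides \eqref{eq:skew} and \eqref{eq:fg}, we use the following facts from \cite[Secs.~2 and~3, App.~A]{SW1}. Here $V^*\in\R^{(n-r)\times n}$ denotes the Gale dual of $V$.

\begin{proposition}[Streltsova and Wagner]\label{prop:SW}
Let $V,V',W\in\R^{r\times n}$.
\begin{enumerate}
\item $g(V\to W)=g(V\to V')+g(V'\to W)$.
\item $g_{j,k}(V\to W)=-g_{k,j}(V^*\to W^*)$. Moreover, $V$ is coneighborly iff $V^*$ is neighborly.
\item If $W$ is neighborly, $j\leq\floor{\frac{r-1}{2}}$, and $k\leq\floor{\frac{n-r-1}{2}}$, then $g_{\leq j,k}(W)$ equals the right-hand side of \eqref{eq:main}.
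\end{enumerate}
\end{proposition}

Part~3 is the equality statement in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:UBT}]
By \eqref{eq:skew}, we have $g_{\leq r,t}(V)=0$ and $g_{\leq j,t}(V)=g_{\leq d-j,t}(V)$. Summation by parts in \eqref{eq:fg} gives
\[
\frac{f_V(x,y)-f_{\cocyclic}(x,y)}{1-y}=\sum_{j=0}^d\sum_t g_{\leq j,t}(V)\,(x+y)^j(1+x)^{d-j}y^t.
\]
The cocyclic configuration has no faces of level at most $k$, so the coefficient of $x^sy^k$ on the left is $f_{s,\leq k}(V)$. Hence $f_{s,\leq k}(V)$ is a linear combination of the numbers $g_{\leq j,t}(V)$ with $j\leq\floor{d/2}$ and $t\leq k$, with nonnegative coefficients that do not depend on $V$. Each of these pairs $(j,t)$ satisfies \eqref{eq:range}, and the claim follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GLBT}]
The configuration $W:=\cocyclic(n,r)^*$ is neighborly. By Proposition~\ref{prop:SW},
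\[
g_{j,\leq k}(V)=-\sum_{t\leq k}g_{t,j}(W\to V^*)=g_{\leq k,j}(W)-g_{\leq k,j}(V^*).
\]
This is nonnegative by Theorem~\ref{thm:main}, applied in rank $n-r$ with $c=0$ and with $j$ and $k$ interchanged.
\end{proof}

We will recognize $g_{\leq j,k}(V)$ as an Euler characteristic by means of the following formula. It is verified in Appendix~\ref{app}.

\begin{lemma}\label{lem:euler}
For $0\leq j\leq d$ and $0\leq k\leq\floor{\frac{n-r-1}{2}}$,
\[
g_{\leq j,k}(V)=\sum_{s=0}^d\sum_{t=0}^k(-1)^{d-s-j}\binom{d-s+k-t}{j}\binom{k-t+d-j}{d-j}f_{s,t}(V).
\]
\end{lemma}

\section{A Vector Space of Dimension $g_{\leq j,k}$}\label{sec:space}

For the rest of the paper, fix $V,j,k,c,q$ as in Theorem~\ref{thm:main}. Set
\[
m:=n-r,\qquad \ell:=d-j,\qquad\text{so that}\qquad n=m+j+\ell+1.
\]
Every face $F$ satisfies $|F_+|+|F_-|\geq m+1$.

\subsection{Two Complexes on a Product of Projective Spaces}

Let $p$ be the prime dividing $q$, and let $K:=\mathbf{F}_p(t_1,\dots,t_n)$ be the field of rational functions in $n$ variables. We work on
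\[
X:=\PP^j\times\PP^\ell
\]
over $K$, with homogeneous coordinates $a_0,\dots,a_j$ and $b_0,\dots,b_\ell$. We regard these as the coefficients of two polynomials $a(T)=\sum a_\mu T^\mu$ and $b(T)=\sum b_\nu T^\nu$, and we define linear forms
\[
x_i:=a(t_i),\qquad y_i:=b(t_i)\qquad(i\in[n]).
\]
Any $j+1$ of the $x_i$ are linearly independent, and so are any $\ell+1$ of the $y_i$. Thus, the forms $x_i$ and $y_i$ that vanish at a given point of $X$ are part of a coordinate system on an affine chart around that point.

Recall that $\OO(u)$ on $\PP^j$ has cohomology only in degree $0$ if $u\geq0$, only in degree $j$ if $u\leq-j-1$, and no cohomology otherwise. The cohomology of $\OO(u,v)$ on $X$ is given by the K\"unneth formula. For a chain complex $\mathcal E$ of quasi-coherent sheaves, we write $\mathcal E(u,v):=\mathcal E\otimes\OO(u,v)$, and we denote its hypercohomology in degree $-i$ by $\HH_i(\mathcal E)$. By the two standard spectral sequences, $\HH_i(\mathcal E)$ is filtered by subquotients of the groups $H^e(\mathcal E_{i+e})$, and also by subquotients of the groups $H^e(\mathcal H_{i+e}(\mathcal E))$, where $\mathcal H$ denotes the homology sheaves.

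\begin{definition}[The complexes $\CC$ and $\DD$]
For $Z\subseteq[n]$ and for a face $F$, define ideal sheaves in $\OO=\OO_X$ by
\[
\JJ_Z:=\prod_{i\in Z}(x_i,y_i)=\bigcap_{i\in Z}(x_i,y_i),\qquad
\CC_F:=\Big(\prod_{i\in F_+}x_i\prod_{i\in F_-}y_i\Big),\qquad
\DD_F:=\JJ_{F_0}\CC_F,
\]
and let $\Pi:=(x_1\cdots x_ny_1\cdots y_n)$. If $F$ is a face of $G$, then $\CC_G\subseteq\CC_F$ and $\DD_G\subseteq\DD_F$. These inclusions, multiplied by the incidence numbers of the cell complex, define chain complexes $\CC$ and $\DD$ with
\[
\CC_h=\bigoplus_{\dim F=h}\CC_F,\qquad\DD_h=\bigoplus_{\dim F=h}\DD_F.
\]
Summing over the vertices gives augmentations $\CC_0\to\OO$ and $\DD_0\to\JJ_{[n]}$.
\end{definition}

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item The homology in degree $h$ of the augmented complex $\CC\to\OO$ is supported on a closed set of dimension at most $h$. In particular, it vanishes for $h=-1$.
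\item The sequence $0\to\Pi\to\DD_d\to\dots\to\DD_0\to\JJ_{[n]}\to0$ is exact, where the first map is given by the fundamental cycle of $S^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a point of $X$, and let $\sigma$ and $\tau$ index the $x_i$ and the $y_i$, respectively, that vanish there. Then $|\sigma|+|\tau|\leq d$, and the local ring at the point is flat over the polynomial ring in the variables $x_i$ ($i\in\sigma$) and $y_i$ ($i\in\tau$). Both complexes arise by base change from complexes of monomial ideals in this polynomial ring, so we can compute their homology one monomial at a time.

Consider a monomial, and let $\sigma'\subseteq\sigma$ and $\tau'\subseteq\tau$ index the variables that do \emph{not} divide it. The monomial lies in $\CC_F$ iff $F$ is contained in
\[
\{u\in S^d\colon\langle v_i,u\rangle\leq0\text{ for }i\in\sigma',\ \langle v_i,u\rangle\geq0\text{ for }i\in\tau'\}.
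\]
So it contributes the reduced homology of this set to the first complex. The at most $d$ vectors involved are linearly independent. Hence the set is contractible if $\sigma'\neq\tau'$, and it is a sphere of dimension $d-s$ if $\sigma'=\tau'$ has $s$ elements. Thus, homology in degree $d-s$ occurs only at points with $|\sigma\cap\tau|\geq s$. These form a set of dimension at most $d-2s$, which proves Part~1.

If $\sigma'\cap\tau'\neq\emptyset$, then the monomial lies neither in $\JJ_{[n]}$ nor in any $\DD_F$. Otherwise, it lies in $\JJ_{[n]}$, and it lies in $\DD_F$ iff it lies in $\CC_F$. So the augmented complex $\DD\to\JJ_{[n]}$ has homology only for $\sigma'=\tau'=\emptyset$, that is, for monomials in $\Pi$. For these, we get the reduced homology of $S^d$.
\end{proof}

Part~2 gives, for all $u,v$, isomorphisms $\HH_i(\DD(u,v))\cong H^{d-i}(\Pi(u,v))$ for $i>0$, and an exact sequence
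\begin{equation}\label{eq:top}
0\longrightarrow H^d(\Pi(u,v))\longrightarrow\HH_0(\DD(u,v))\longrightarrow H^0(\JJ_{[n]}(u,v)).
\end{equation}

\subsection{Multiplication by the Resultant}

Let $\rho$ be the resultant of $a(T)$ and $b(T)$, a form of bidegree $(\ell,j)$. It vanishes wherever $x_i=y_i=0$, so it is a section of $\JJ_Z(\ell,j)$ for every $Z$. Hence multiplication by $\rho$ is a map of complexes $\CC\to\DD(\ell,j)$.

\begin{lemma}\label{lem:res}
If $u+v=|Z|-j-\ell-1$, then $\rho\colon\OO(u,v)\to\JJ_Z(u+\ell,v+j)$ induces isomorphisms on all cohomology groups.
\end{lemma}

\begin{proof}
We prove this for arbitrary $j,\ell\geq0$, by induction on $j+\ell$. If $j=0$ or $\ell=0$, then $\JJ_Z=\OO$ and $\rho$ vanishes nowhere, so the claim is clear.

Let $j,\ell\geq1$, let $i\in Z$, and set $Z':=Z\setminus\{i\}$. We identify $\bar X:=\{x_i=0\}$ with $\PP^{j-1}\times\PP^\ell$ by writing $a(T)=(T-t_i)\bar a(T)$, and we use bars for the corresponding objects on $\bar X$. For $i'\neq i$, the form $x_{i'}$ restricts to a nonzero multiple of $\bar x_{i'}$. The form $\rho$ restricts to $\pm y_i\bar\rho$. The restriction map $\JJ_Z\to\OO_{\bar X}$ has kernel $x_i\JJ_{Z'}$ and image $y_i\bar\JJ_{Z'}$. So we get a commutative diagram with exact rows:
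\[
\begin{array}{ccccccccc}
0&\to&\OO(u-1,v)&\xrightarrow{x_i}&\OO(u,v)&\to&\OO_{\bar X}(u,v)&\to&0\\[2pt]
&&\big\downarrow{\scriptstyle\rho}&&\big\downarrow{\scriptstyle\rho}&&\big\downarrow{\scriptstyle\pm\bar\rho}\\[2pt]
0&\to&\JJ_{Z'}(u-1+\ell,v+j)&\xrightarrow{x_i}&\JJ_Z(u+\ell,v+j)&\to&\bar\JJ_{Z'}(u+\ell,v+j-1)&\to&0
\end{array}
\]
By induction, the right vertical map is an isomorphism on cohomology. Hence the claims for $(Z,u,v)$ and $(Z',u-1,v)$ are equivalent. By symmetry, so are the claims for $(Z,u,v)$ and $(Z',u,v-1)$.

These equivalences connect all admissible triples, so it is enough to check one of them. For $Z=\emptyset$ and $(u,v)=(-j-\ell,-1)$, the two sheaves are $\OO(-j-\ell,-1)$ and $\OO(-j,j-1)$, and neither has any cohomology.
\end{proof}

Let $\CC^{\leq k}\subseteq\CC$ be the subcomplex formed by the faces of level at most $k$, and define
\[
U:=\HH_0\big(\CC^{\leq k}(m-k,k)\big).
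\]

\begin{proposition}\label{prop:U}
\begin{enumerate}
\item Multiplication by $\rho$ is an isomorphism
\[
\HH_0(\CC(m-k,k))\longrightarrow\HH_0(\DD(m-k+\ell,k+j)).
\]
\item The space $U$ embeds into $\HH_0(\CC(m-k,k))$, and $\dim_KU=g_{\leq j,k}(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For every face $F$, we have $\CC_F(m-k,k)\cong\OO(u,v)$ with
\[
u=m-k-|F_+|,\qquad v=k-|F_-|,\qquad u+v=|F_0|-j-\ell-1.
\]
Lemma~\ref{lem:res} therefore applies to each face, and $\rho$ induces isomorphisms on all the groups $\HH_i$. This proves Part~1.

Next, we show that $\HH_i(\CC(m-k,k))=0$ for $i\neq0$. For $i<0$, this follows from Lemma~\ref{lem:local}(1), because $\OO(m-k,k)$ has no higher cohomology. For $i>0$, the group is isomorphic to $H^{d-i}$ of the line bundle
\[
\Pi(m-k+\ell,k+j)\cong\OO\big(-k-j-1,\,-(m-k)-\ell-1\big),
\]
which has cohomology only in degree $d$.

The faces with $|F_-|\leq k$ form a subcomplex of the arrangement, and so do the faces with $|F_+|\leq m-k$. These subcomplexes are disjoint, since $|F_+|+|F_-|\geq m+1$. For a face in neither of them, we have $u,v\leq-1$ and $u+v\geq-j-\ell-1$. Then $u\geq-j$ or $v\geq-\ell$, so $\OO(u,v)$ has no cohomology. It follows that $\HH_i(\CC^{\leq k}(m-k,k))$ is a direct summand of $\HH_i(\CC(m-k,k))$ for every $i$. In particular, it vanishes for $i\neq0$, and
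\[
\dim U=\sum_{|F_-|\leq k}(-1)^{\dim F}\chi\big(\CC_F(m-k,k)\big).
\]
If $|F_0|=s$ and $|F_-|=t\leq k$, then $u=-(d-s+k-t)-1$ and $v=k-t$, so
\[
\chi(\OO(u,v))=(-1)^j\binom{d-s+k-t}{j}\binom{k-t+\ell}{\ell}.
\]
Now apply Lemma~\ref{lem:euler}.
\end{proof}

The augmentation of $\CC$ induces a linear map
\[
\varepsilon\colon U\longrightarrow H^0(\OO(m-k,k)).
\]
The target has dimension $\binom{m-k+j}{j}\binom{k+\ell}{k}$, which is the right-hand side of \eqref{eq:main}. To prove Theorem~\ref{thm:main}, it remains to show that $\varepsilon$ is injective.

\section{The Partial Frobenius Map}\label{sec:frob}

Let $\phi$ be the ring endomorphism of $K[a_0,\dots,a_j,b_0,\dots,b_\ell]$ given by
\[
\phi(\lambda)=\lambda^q\quad(\lambda\in K),\qquad\phi(a_\mu)=a_\mu,\qquad\phi(b_\nu)=b_\nu^q.
\]
It takes bidegree $(u,v)$ to bidegree $(u,qv)$, and
\[
\phi(x_i)=x_i':=a(t_i^q),\qquad\phi(y_i)=y_i^q.
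\]
Define $\CC'$, $\DD'$, $\JJ'_Z$, and $\Pi'$ as before, with $x_i'$ in place of $x_i$ and with the same $y_i$. Any $j+1$ of the $x_i'$ are linearly independent, so Lemma~\ref{lem:local} and \eqref{eq:top} hold for these objects too.

The map $\phi$ acts on the \v{C}ech complexes of the standard affine cover of $X$. It sends each of the ideals $\CC_F$, $\DD_F$, $\JJ_Z$, $\Pi$ into its primed counterpart, and it commutes with the boundary maps. So it induces maps on cohomology and hypercohomology, which we also call $\phi$. These maps are \emph{semilinear}: they are additive and satisfy $\phi(\lambda z)=\lambda^q\phi(z)$ for $\lambda\in K$.

\subsection{Vanishing on the Kernel}

We use the following classical theorem \cite[Satz~12.1]{DP}. It also follows from Quillen's d\'ecalage formula \cite[I.4.3.2.1]{Illusie}. As usual, $\pi_i$ of a simplicial vector space is the $i$-th homology of its associated chain complex, and $\Sym^q$ is applied in each simplicial degree.

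\begin{theorem}[Dold and Puppe]\label{thm:DP}
If $M$ is a simplicial vector space with $\pi_0M=0$, then $\pi_i\Sym^q(M)=0$ for all $i<q$.
\end{theorem}

The map $\phi$ is not a $q$-th power map, because it fixes the $a_\mu$. To apply Theorem~\ref{thm:DP}, we first separate the two sets of variables.

A \emph{diagram} $M$ is a family of $K$-vector spaces $M_A$, $A\subseteq[n]$, with compatible linear maps $M_A\to M_{A'}$ for $A\subseteq A'$. It determines the graded $K[X_1,\dots,X_n]$-module
\[
\bigoplus_{\mu\in\mathbf N^n}M_{\supp\mu}X^\mu
\]
(a squarefree module in the sense of Yanagawa \cite{Yanagawa}). We tensor this module with $K[a_0,\dots,a_j]$ along $X_i\mapsto x_i$, and we denote the associated sheaf on $\PP^j$ by $\Phi(M)$. The sheaf $\Phi'(M)$ is defined in the same way, using the $x_i'$. A semilinear map of diagrams $M\to N$, together with $\phi$, induces a semilinear map from the \v{C}ech complex of $\Phi(M)(u)$ to that of $\Phi'(N)(u)$.

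\begin{lemma}\label{lem:diagram}
The functors $\Phi$ and $\Phi'$ are exact. If $M_A=0$ whenever $n-|A|<c$, then $\Phi'(M)$ is supported on a closed set of dimension at most $j-c$.
\end{lemma}

\begin{proof}
Consider a point of $\PP^j$, and let $\sigma$ index the $x_i$ that vanish there. The other $x_i$ are units at this point. So the stalk of $\Phi(M)$ is obtained from the $K[X_i\colon i\in\sigma]$-module
\[
\bigoplus_{\mu\in\mathbf N^\sigma}M_{([n]\setminus\sigma)\cup\supp\mu}X^\mu
\]
by flat base change to the local ring. This is exact in $M$. Under the stated assumption, the stalk vanishes if $|\sigma|<c$. The same argument applies to $\Phi'$.
\end{proof}

\begin{proposition}\label{prop:vanish}
If $\alpha\in U$ and $\varepsilon(\alpha)=0$, then $\phi(\alpha)=0$ in $\HH_0(\CC'(m-k,qk))$.
\end{proposition}

\begin{proof}
Let $S:=K[Y_1,\dots,Y_n]$, and make $K[b]=K[b_0,\dots,b_\ell]$ an $S$-algebra by $Y_i\mapsto y_i$. We call the usual grading of these rings the \emph{weight}, and we write $N^{[w]}$ for the part of weight $w$ of a graded object $N$. Note that \eqref{eq:range} implies $qk\leq m$.

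\emph{Step 1: Passing to $\PP^j$.} For $A\subseteq[n]$, let $E_A$ be the following complex of free $S$-modules. Its term in degree $0$ is $S$. Its term in degree $h+1$ is the direct sum of the principal ideals $(\prod_{i\in F_-}Y_i)$, taken over all $h$-dimensional faces $F$ with $F_+\subseteq A$. The differential is the augmented cellular boundary map. The complexes $E_A$ form a complex of diagrams $E$. Raising to the $q$-th power in each ideal is a semilinear endomorphism of $E$.

By construction, $\Phi((E\otimes_SK[b])^{[k]})$ is the direct image on $\PP^j$ of the augmented complex $\CC^{\leq k}(0,k)\to\OO(0,k)$, with degrees raised by one. The terms of this complex have no higher direct images, since $|F_-|\leq k$. As $\varepsilon(\alpha)=0$, the class $\alpha$ is therefore the image of an element of the left-hand group in
\begin{equation}\label{eq:H1}
\HH_1\Big(\Phi\big((E\otimes_SK[b])^{[k]}\big)(m-k)\Big)\longrightarrow
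\HH_1\Big(\Phi'\big((E\otimes_SK[b])^{[qk]}\big)(m-k)\Big).
\end{equation}
Here the arrow is induced by the $q$-th power map. The right-hand group maps naturally to $\HH_0(\CC'(m-k,qk))$, and these maps commute with $\phi$. So it suffices to show that \eqref{eq:H1} is the zero map.

\emph{Step 2: The complex $E_A$ is a resolution in weights at most $m$.} Let $I_A\subseteq S$ be the ideal with $H_0(E_A)=S/I_A$. Consider a monomial in $S$ with support $B$, where $|B|\leq m$. The corresponding component of $E_A$ is the augmented chain complex of the faces with $F_+\subseteq A$ and $F_-\subseteq B$. The union of these faces is the intersection of $S^d$ with a closed convex cone. This cone contains no line, because otherwise both $F$ and $-F$ would occur for some face $F$, and then $F_+\cup F_-\subseteq B$. So the union is empty or contractible. Hence $E_A\to S/I_A$ is a quasi-isomorphism in weights at most $m$.

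\emph{Step 3: Passing to simplicial rings.} Let $Q$ be the bar construction, with
\[
Q_e=S\otimes_KS^{\otimes_Ke}\otimes_KK[b].
\]
It is a simplicial commutative graded $S$-algebra, and its chain complex is a free resolution of the $S$-module $K[b]$, with generators of nonnegative weight. Set $R_A:=(S/I_A)\otimes_SQ$. The maps
\[
E_A\otimes_SK[b]\longleftarrow E_A\otimes_SQ\longrightarrow R_A
\]
are natural in $A$ and commute with the $q$-th power maps. The first is a quasi-isomorphism because $E_A$ is a bounded complex of free modules. The second is a quasi-isomorphism in weights at most $m$, by Step~2. Since $\Phi$ and $\Phi'$ are exact and $qk\leq m$, we may replace $E\otimes_SK[b]$ by $R$ in \eqref{eq:H1}.

If $n-|A|<c$, then $[n]\setminus A$ is extremal, so some face has $F_+=A$ and $F_-=\emptyset$. In this case $I_A=S$ and $R_A=0$.

\emph{Step 4: Factoring through a symmetric power.} Let $M_A$ be the kernel of the map from $R_A^{[k]}$ onto the constant simplicial vector space $\pi_0R_A^{[k]}$. Then $\pi_0M_A=0$. A complex with homology only in degree $0$ has $\HH_1=0$, so the map
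\[
\HH_1\big(\Phi(M)(m-k)\big)\longrightarrow\HH_1\big(\Phi(R^{[k]})(m-k)\big)
\]
is surjective. On $M_A$, the $q$-th power map factors as
\[
M_A\xrightarrow{\ z\mapsto z^q\ }\Sym_K^q(M_A)\xrightarrow{\ \text{multiplication}\ }R_A^{[qk]}.
\]
The first map is semilinear because $q$ is a power of the characteristic. Both maps are simplicial and natural in $A$. Thus, it is enough to show that
\[
\HH_1\big(\Phi'(\Sym^qM)(m-k)\big)=0.
\]
This group is filtered by subquotients of the groups $H^e\big(\PP^j,\Phi'(\pi_{e+1}\Sym^qM)(m-k)\big)$. For $e\leq q-2$, they vanish by Theorem~\ref{thm:DP}. For $e\geq q-1$, we have $e>j-c$ by \eqref{eq:range}. By Lemma~\ref{lem:diagram}, $e$ then exceeds the dimension of the support, so these groups vanish as well.
\end{proof}

\subsection{Injectivity on Top Cohomology}

The next lemma is the only place where we need the $t_i$ to be independent variables, and not just distinct. Let $\Pi_y$ be the ideal sheaf $(y_1\cdots y_n)$ on $\PP^\ell$.

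\begin{lemma}\label{lem:detect}
If $w\geq0$ and $qw+\ell+1\leq n$, then the $q$-th power map
\[
H^\ell(\PP^\ell,\Pi_y(w))\longrightarrow H^\ell(\PP^\ell,\Pi_y(qw))
\]
is injective.
\end{lemma}

\begin{proof}
This is clear for $\ell=0$, so let $\ell\geq1$. For $B\subseteq[n]$, let $L_B\subseteq\PP^\ell$ be the subspace where $y_i=0$ for all $i\in B$. The hyperplanes $y_i=0$ have normal crossings, so the alternating restriction maps form an exact sequence
\[
0\to\Pi_y\to\OO\to\bigoplus_{|B|=1}\OO_{L_B}\to\dots\to\bigoplus_{|B|=\ell}\OO_{L_B}\to0.
\]
After twisting by $w\geq0$, the terms following $\Pi_y$ have no higher cohomology. Hence $H^\ell(\Pi_y(w))$ is the cokernel of the last map on global sections.

We make this explicit. If $|B|=\ell$, then $L_B$ is the point given by the polynomial $\prod_{i\in B}(T-t_i)$, and we evaluate forms at this monic representative. For disjoint sets $B_1$ and $B_2$, let $\sgn(B_1,B_2)$ be the sign of the permutation that sorts the increasing list of $B_1$ followed by that of $B_2$. A class in $H^\ell(\Pi_y(w))$ is represented by a family $z=(z_B)_{|B|=\ell}$ of elements of $K$. The families that represent zero are spanned by the following \emph{trivial} ones. Choose a set $B'$ of size $\ell-1$ and a polynomial $\gamma\in K[T]$ of degree at most $w$, and set
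\[
z_{B'\cup\{i\}}=\sgn(\{i\},B')\,\gamma(t_i)\quad(i\notin B'),\qquad z_B=0\quad(B\not\supseteq B').
\]
The same description holds with $qw$ in place of $w$, and the map in the lemma sends $(z_B)$ to $(z_B^q)$.

Fix $D\subseteq[n]$ with $|D|=w+1$. Every class in degree $w$ has a representative with $z_B=0$ whenever $B\cap D\neq\emptyset$. Indeed, let $i\in B\cap D$, and take $B'=B\setminus\{i\}$ and a polynomial $\gamma$ of degree $w$ whose roots are the $t_{i'}$, $i'\in D\setminus\{i\}$. Subtracting a multiple of this trivial family makes $z_B$ zero. The only other entries that change belong to sets with fewer elements in $D$. So we can proceed by descending induction on $|B\cap D|$.

For $G\subseteq[n]$, let $\Delta(G)$ be the Vandermonde determinant of the $t_i$, $i\in G$. If $|G|=qw+\ell+1$, then the linear functional
\[
z\longmapsto\sum_{B\subseteq G}\sgn(B,G\setminus B)\,z_B\,\Delta(G\setminus B)
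\]
vanishes on all trivial families of degree $qw$. This is clear if $B'\not\subseteq G$. Otherwise, its value is, up to sign, the determinant with rows $(\gamma(t_i),1,t_i,\dots,t_i^{qw})$, $i\in G\setminus B'$. This determinant is zero since $\deg\gamma\leq qw$.

Now let $z$ be normalized as above, and suppose that $(z_B^q)$ represents zero. Let $B_0$ be a set of size $\ell$ disjoint from $D$, and choose $G\supseteq B_0\cup D$ of size $qw+\ell+1$. Then
\begin{equation}\label{eq:vand}
\sum_{B\subseteq G\setminus D}\pm z_B^q\,\Delta(G\setminus B)=0.
\end{equation}
The monomials $t_1^{e_1}\cdots t_n^{e_n}$ with $0\leq e_i<q$ form a basis of $K$ over its subfield of $q$-th powers. The determinant $\Delta(G\setminus B_0)$ contains, with coefficient $\pm1$, every monomial in its variables whose exponents are $0,1,\dots,qw$ in some order. Choose such a monomial in which the variables indexed by $D$ have the exponents $0,q,\dots,wq$, and let $e$ be its exponent vector modulo $q$. Then $\Delta(G\setminus B_0)$ has a nonzero coordinate at $t^e$, and $e_i\neq0$ for all $i\in G\setminus(B_0\cup D)$.

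Every other set $B$ in \eqref{eq:vand} contains such an index $i$. Then $\Delta(G\setminus B)$ does not involve $t_i$, so its coordinate at $t^e$ is zero. Taking this coordinate in \eqref{eq:vand} gives $z_{B_0}=0$. Since $B_0$ was arbitrary, $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha\in U$ with $\varepsilon(\alpha)=0$. We have to show that $\alpha=0$. By Proposition~\ref{prop:U}, it suffices to show that $\rho\alpha=0$ in $\HH_0(\DD(u,w))$, where $u:=m-k+\ell$ and $w:=k+j$.

The augmentation of $\rho\alpha$ is $\rho\,\varepsilon(\alpha)=0$. By \eqref{eq:top}, $\rho\alpha$ is the image of a class $\eta\in H^d(\Pi(u,w))$. The form $\phi(\rho)$ lies in every ideal $(x_i',y_i)$, so multiplication by it is a map $\CC'\to\DD'(\ell,qj)$. By Proposition~\ref{prop:vanish},
\[
\phi(\rho\alpha)=\phi(\rho)\,\phi(\alpha)=0\qquad\text{in }\HH_0(\DD'(u,qw)).
\]
The sequence \eqref{eq:top} for $\DD'$ now shows that $\phi(\eta)=0$ in $H^d(\Pi'(u,qw))$.

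By the K\"unneth formula,
\[
H^d(\Pi(u,w))=H^j\big(\PP^j,(x_1\cdots x_n)(u)\big)\otimes_KH^\ell\big(\PP^\ell,\Pi_y(w)\big).
\]
The first factor has a basis consisting of the \v{C}ech classes $e_\mu=x_1\cdots x_n\,a^\mu$, where $\mu$ ranges over the vectors of $j+1$ negative integers with sum $u-n$. The map $\phi$ sends it to the analogous basis $e'_\mu=x'_1\cdots x'_n\,a^\mu$. If we write $\eta=\sum_\mu e_\mu\otimes\eta_\mu$, then
\[
0=\phi(\eta)=\sum_\mu e'_\mu\otimes\phi(\eta_\mu),
\]
so $\phi(\eta_\mu)=0$ for all $\mu$. On $K[b]$, the map $\phi$ is the $q$-th power map, and \eqref{eq:range} gives $qw+\ell+1\leq m+j+\ell+1=n$. By Lemma~\ref{lem:detect}, every $\eta_\mu$ is zero. Hence $\rho\alpha=0$.
\end{proof}

\begin{remark}\label{rem:limit}
Section~\ref{sec:space} is valid for all $k\leq\floor{\frac{n-r-1}{2}}$. So Conjecture~\ref{conj} would follow in full if $\varepsilon$ were injective in that whole range, in some characteristic. We do not know whether it is. The argument above needs $q\geq j+2-c$ for the vanishing in Proposition~\ref{prop:vanish}, and $q(j+k)\leq n-r+j$ for the injectivity in Lemma~\ref{lem:detect}. For $k$ close to $n/2$, the second condition forces $q=2$, and the first then requires $j\leq c$.
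\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:euler}}\label{app}

Let $\ell=d-j$. Define a linear functional on polynomials $f(x,y)$ by extracting a coefficient of a power series in $u$ and $v$:
\[
\Lambda(f):=(-1)^{\ell}\,[u^jv^k]\ \frac{(1+u)^{d+k}}{(1-v)^{\ell+1}}\,f\Big(\frac{-1}{1+u},\frac{v}{1+u}\Big).
\]
We have $\Lambda(x^sy^t)=0$ for $t>k$. For $s\leq d$ and $t\leq k$,
\[
\Lambda(x^sy^t)=(-1)^{d-s-j}\binom{d-s+k-t}{j}\binom{k-t+\ell}{\ell}.
\]
So the right-hand side in Lemma~\ref{lem:euler} is $\Lambda(f_V)$. Moreover, $\Lambda(f_{\cocyclic})=0$, because the cocyclic configuration has no faces of level at most $k$.

By \eqref{eq:fg}, it remains to evaluate $\Lambda$ on the polynomials $(x+y)^i(1+x)^{r-i}y^t$. The substitution turns $1+x$ into $u/(1+u)$ and $x+y$ into $-(1-v)/(1+u)$. With $e:=k-t$ and $w:=i-\ell-1=j-(r-i)$, we obtain
\[
\Lambda\big((x+y)^i(1+x)^{r-i}y^t\big)=(-1)^{w+1}\,[u^wv^e]\,(1+u)^{e-1}(1-v)^w.
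\]
This is zero if $w<0$ or $e<0$. If $w\geq0$ and $e\geq1$, it is zero as well, since a nonzero coefficient would require both $w\leq e-1$ and $e\leq w$. If $w\geq0$ and $e=0$, it equals $-1$. Using \eqref{eq:skew}, we conclude that
\[
\Lambda(f_V)=-\sum_{i\geq r-j}g_{i,k}(V)=\sum_{i\leq j}g_{i,k}(V)=g_{\leq j,k}(V).\qquad\qed
\]

\end{document}
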